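\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\e}{\mathrm{e}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\setenumerate{label={\normalfont(\roman*)}}
\numberwithin{equation}{section}

\title{Optimal mixing of the switch chain\\ on graphs with heavy-tailed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The switch chain randomizes a simple graph by repeatedly exchanging the endpoints of two edges, and is the standard way to produce null models with prescribed degrees. We show that for power-law degrees with any exponent $\tau>2$ its mixing time is of order $n\log n$. More generally, let $M$ be the sum of all degrees, $\Delta$ the maximal degree, and $J$ the sum of the $\Delta$ largest degrees. The mixing time is $\Theta(M\log M)$ when $J\le M^{1-\gamma}$ for a fixed $\gamma>0$, and $O(M\log^2M)$ when $J\le cM/\log M$. In particular, it is $\Theta(nd\log n)$ for $d$-regular graphs with $d\le n^{1-\gamma}$. The same bounds hold for bipartite graphs. The proof classifies pairs of vertices by the product of their degrees. Only pairs with a large product feel the ban on multiple edges, and the chain quickly forgets these pairs.
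\end{abstract}

\section{Introduction}

Real-world networks are routinely compared with random graphs that have the same degrees. A statistic such as the number of triangles is considered remarkable only when it differs from its value in such a null model. The natural null model is the uniform distribution on all simple graphs with the observed degree sequence. Observed degrees often follow a power law with exponent $\tau\in(2,3)$, and then the configuration model is almost never simple. In practice, samples are therefore produced by the \emph{switch chain}. This Markov chain starts from the observed graph. In each step it picks two edges and exchanges their endpoints, unless this would create a self-loop or a multiple edge~\cite{fosdick,milo}.

Experiments suggest that the number of steps needed is roughly proportional to the number of edges~\cite{milo}. The proven bounds are much larger. The rigorous study of the chain started with Kannan, Tetali and Vempala~\cite{ktv}. Cooper, Dyer and Greenhill~\cite{cdg} proved a polynomial bound for regular graphs, and expected the true order to be $n\log n$ for fixed degree. Greenhill and Sfragara~\cite{gs} obtained the bound $O(\Delta^{14}M^{10}\log M)$ when $3\le\Delta\le\sqrt M/3$, where $\Delta$ is the maximal degree and $M$ the sum of the degrees. Polynomial mixing was then extended to stable degree sequences~\cite{ak,egmmss}, and Gao and Greenhill~\cite{gg} showed that these include power laws with any $\tau>2$. All these polynomials have high degree; see~\cite{greenhill} for a survey.

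The closest earlier results are those of Tikhomirov and Youssef on $d$-regular \emph{bipartite} graphs. For $3\le d\le n^{c}$ with $c$ small, they proved that the relaxation time is $O(nd)$, so that the mixing time is $O((nd)^2\log(nd))$~\cite{ty1}. For fixed $d$, they proved the optimal bound $O(n\log n)$~\cite{ty2}. We know of no earlier near-linear bound that allows for growing degrees. The standard bound through the relaxation time cannot provide one, because it loses the logarithm of the number of graphs, which for sparse sequences is of order $M\log M$.

In this paper we show that the mixing time is $\Theta(M\log M)$ for a large class of degree sequences. The class contains all power laws with $\tau>2$, where $\Delta$ can be far above $\sqrt M$, and all regular sequences with $d\le n^{1-\gamma}$.

Our starting point is the analysis of clustering by van der Hofstad, van Leeuwaarden and Stegehuis~\cite{hls}. They use that the single-edge constraint affects a pair $u,v$ through the ratio $d_ud_v/M$, and they split the pairs accordingly. Large products make an edge likely, but large degrees are rare, and this trade-off determines which pairs matter. We apply such a split to the pairs on which two copies of the switch chain disagree. Disagreements with a small product evolve almost as if there were no constraint, and we remove them by an averaging argument. Disagreements with a large product interact strongly with the constraint, but the trade-off shows that they soon turn into disagreements with a small product.

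Section~\ref{sec:basic} defines the chain and the two types of pairs. Section~\ref{sec:main} states the results and reduces the main upper bound to Propositions~\ref{prop:light} and~\ref{prop:heavy}. After the preliminaries in Section~\ref{sec:prelim}, these propositions are proved in Sections~\ref{sec:light} and~\ref{sec:heavy}. The last section also contains the remaining proofs.

\section{Basic notions}\label{sec:basic}

\paragraph{Notation.}
Logarithms are natural, $[n]=\{1,\dots,n\}$, and $C$ denotes an absolute constant that may change from line to line. An event holds with high probability (w.h.p.) if its probability tends to one as $n\to\infty$. We write $X_n=O_{\prob}(a_n)$ when $X_n/a_n$ is tight. A graph is identified with its set of edges, and $uv$ denotes the unordered pair $\{u,v\}$.

\paragraph{Graphs with given degrees.}
Let $d_1\ge\dots\ge d_n\ge1$ be a graphical sequence. Let $\Omega$ be the set of simple graphs on $[n]$ with these degrees, and let $\pi$ be the uniform distribution on $\Omega$. Define
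\begin{equation}
M=\sum_{v=1}^n d_v,\qquad \Delta=d_1,\qquad J=\sum_{v=1}^{\Delta}d_v .
\end{equation}
The parameter $J$ was used in~\cite{gw,go,gg} to bound numbers of paths of length two. We call the vertices $1,\dots,\Delta$ \emph{hubs}. For every $G\in\Omega$ and every vertex $u$,
\begin{equation}\label{eq:J}
\Delta\le J,\qquad \sum_{v\colon uv\in G}d_v\le J,\qquad\text{and}\qquad d_ud_v\le J\quad\text{if $v$ is not a hub}.
\end{equation}
The last bound holds because $d_v\le J/\Delta$ for $v>\Delta$.

\paragraph{The switch chain.}
Let $u,v,y,z$ be distinct, with $uv,yz\in G$ and $uy,vz\notin G$. A \emph{switch} replaces $uv,yz$ by $uy,vz$. We say that it \emph{involves} these four pairs. Any two graphs in $\Omega$ are joined by a sequence of at most $M/2$ switches~\cite{will}.

The switch chain has transition probability $K(G,G')=q$ when $G$ and $G'$ differ by a switch, and it stays at $G$ with the remaining probability. We allow any
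\begin{equation}
M^{-2}\le q\le4M^{-2}.
\end{equation}
Choosing two oriented edges independently and exchanging their heads, when the result is simple, gives $q=4M^{-2}$. The chain in~\cite{cdg,gs} picks two disjoint edges and one of the three matchings of their endpoints. This gives $q=(8/3+O(\Delta/M))M^{-2}$, so that this chain and its lazy version are covered as well.

Since $K$ is symmetric, $\pi$ is stationary. The \emph{mixing time} $\tmix(\delta)$ is the smallest $t$ such that $\|K^t(G,\cdot)-\pi\|_{\mathrm{TV}}\le\delta$ for all $G\in\Omega$, and $\tmix=\tmix(1/4)$. The \emph{relaxation time} is $\trel=1/(1-\lambda_*)$, where $\lambda_*$ is the largest modulus of an eigenvalue of $K$ with a nonconstant eigenfunction.

\paragraph{Light and heavy pairs.}
A pair $uv$ is \emph{light} when $d_ud_v\le100J$, and \emph{heavy} otherwise. A switch is light when all four pairs that it involves are light. For $f\colon\Omega\to\mathbb R$, let
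\begin{equation}
\ell(f)=\max\{|f(G)-f(G')|\colon G\text{ and }G'\text{ differ by a switch}\}.
\end{equation}
Let $\ell_0(f)$ be the same maximum over light switches, and $\ell_1(f)$ the maximum over switches that involve at most one heavy pair. Thus $\ell_0(f)\le\ell_1(f)\le\ell(f)$.

\section{Main results}\label{sec:main}

Our main theorem bounds the mixing time in terms of $M$ and $J$ only.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for every graphical sequence with $J\le cM/\log M$ and every $\delta\in(0,1/4]$,
\begin{equation}\label{eq:mainmix}
\frac{M}{10}\log\frac MJ\le\tmix(\delta)\le C\,\frac{M\log M\,\log(M/\delta)}{\log\big(M/(J\log M)\big)},
\end{equation}
and
\begin{equation}\label{eq:mainrel}
\frac M8\le\trel\le C\,\frac{M\log M}{\log\big(M/(J\log M)\big)}.
\end{equation}
\end{theorem}

The mixing time is therefore $O(M\log^2M)$ in the entire range of the theorem. The upper and lower bounds match as soon as $J/M$ is polynomially small:

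\begin{theorem}\label{thm:cases}
Fix $\gamma\in(0,1)$, $\tau>2$ and $A>0$. The following hold as $n\to\infty$, with implicit constants that depend only on these parameters.
\begin{enumerate}
\item \textup{(General degrees.)} If $J\le M^{1-\gamma}$, then $\tmix=\Theta(M\log M)$ and $\trel=\Theta(M)$.
\item \textup{(Regular graphs.)} If all degrees equal $d\le n^{1-\gamma}$ and $nd$ is even, then $\tmix=\Theta(nd\log n)$ and $\trel=\Theta(nd)$.
\item \textup{(Scale-free graphs.)} If $M$ is even and at most $Ank^{1-\tau}$ vertices have degree at least $k$, for all $k\ge1$, then $\tmix=\Theta(n\log n)$ and $\trel=\Theta(n)$. The same holds w.h.p.\ for i.i.d.\ copies of an integer variable $D\ge1$ with $\prob(D\ge k)\le Ak^{1-\tau}$, where one degree is increased by one if the sum is odd.
\end{enumerate}
\end{theorem}

Thus, on a scale-free network, $O(\log n)$ attempted switches per edge suffice from any starting graph, and this order cannot be improved. We have not tried to optimize the constants. Our method does not cover sequences with $J$ of order $M$, such as dense regular graphs, and it does not decide whether the chain has a cutoff.

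\paragraph{Where the single-edge constraint matters.}
Let us explain the result informally, measuring time in units of $M$ steps. Every edge is selected at a rate of order one, while a pair $uv$ is proposed as a new edge at a rate of order $d_ud_v/M$. Two copies of the chain that disagree on $uv$ may react differently to this proposal. For a light pair the rate is $O(J/M)$. Such a conflict is then unlikely during the $O(\log M)$ time units that an unconstrained chain needs to forget a switch.

For a heavy pair, the rate can be a positive power of $n$. However, the first accepted proposal also ends the disagreement on $uv$. The new disagreements concern random neighbors of $u$ and $v$. A vertex of degree $k$ has few neighbors of degree much larger than $J/k$, so these new disagreements are usually light. This is a deterministic counterpart of the trade-off in~\cite{hls}, where the critical degree for a neighbor is of order $n/k$. We need the deterministic version because the chain may start from any graph.

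\paragraph{Concentration.}
The proof also gives a bounded-differences inequality for the uniform distribution:

\begin{theorem}\label{thm:conc}
Under the assumptions of Theorem~\ref{thm:main}, every $f$ with $\ell(f)\le1$ satisfies
\begin{equation}
\pi\big(|f-\pi(f)|\ge s\big)\le2\exp\Big(-\frac{s^2}{CM\log M}\Big),\qquad s>0.
\end{equation}
\end{theorem}

\paragraph{Bipartite graphs.}
Now let $\Omega$ consist of the simple graphs with given degrees and a given bipartition, and allow only switches that respect the bipartition. The parameters $M,\Delta,J$ refer to the degrees on both sides together. The next result extends the optimal mixing bound of~\cite{ty2} from fixed $d$ to $d\le n^{1-\gamma}$, and to irregular degrees.

\begin{theorem}\label{thm:bip}
Theorems~\ref{thm:main} and~\ref{thm:conc} also hold for bipartite graphs with $\Delta\ge2$.
\end{theorem}

\paragraph{Random transpositions.}
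Without the constraint, the switch chain is a projection of the random transposition shuffle, whose mixing time is known from representation theory~\cite{ds,dh}. We instead use path coupling~\cite{bd} over many steps, as Berestycki and \c{S}eng\"ul~\cite{bs} did for the shuffle. Two shuffles can be coupled by positions or by labels, and this freedom was exploited by Burton and Kovchegov~\cite{bk}. We choose between the two by a fair coin. Given the moves of the first copy, the law of the disagreement then follows a two-particle version of the averaging process~\cite{al}, and this law quickly forgets its starting point.

\subsection{Overview of the proof}\label{sec:overview}

We show that a suitable power of $K$ contracts $\ell$. From now on we assume that
\begin{equation}\label{eq:standing}
J\le10^{-5}M,
\end{equation}
which follows from $J\le cM/\log M$ when $c$ is small. Lemma~\ref{lem:route} below shows that
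\begin{equation}\label{eq:27}
\ell(f)\le27\,\ell_1(f).
\end{equation}
It therefore suffices to study light switches and switches with one heavy pair.

\begin{proposition}[Light switches]\label{prop:light}
For all $f$ and $t\ge0$,
\begin{equation}
\ell_0(K^tf)\le\min\big\{2,M\e^{-t/(16M)}\big\}\,\ell(f)+\frac{16000\,Jt}{M^2}\max_{0\le s\le t}\ell(K^sf).
\end{equation}
\end{proposition}

\begin{proposition}[Heavy pairs]\label{prop:heavy}
For all $f$,
\begin{equation}
\ell_1(Kf)\le\max\Big\{\Big(1-\frac1{8M}\Big)\ell_1(f),\ 460\,\ell_0(f),\ \ell_0(Kf)\Big\}.
\end{equation}
\end{proposition}

These propositions imply the upper bounds in Theorem~\ref{thm:main}, as follows. Let $\ell(f)=1$ and put
\[
f_t=K^tf,\qquad T=\lceil32M\log M\rceil,\qquad\theta=\frac{32000\,JT}{M^2},\qquad\Lambda=\max_{t\le2T}\ell(f_t).
\]
Proposition~\ref{prop:light} gives $\ell_0(f_t)\le2+\theta\Lambda$ for $t\le2T$. By Proposition~\ref{prop:heavy} and induction, $\ell_1(f_t)\le460(2+\theta\Lambda)$ for these $t$. Hence $\Lambda\le C_1(2+\theta\Lambda)$ by~\eqref{eq:27}, with $C_1=27\cdot460$. For $c$ small we have $C_1\theta\le1/2$, and so
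\begin{equation}\label{eq:apriori}
\Lambda\le4C_1 .
\end{equation}
For $T\le t\le2T$, Proposition~\ref{prop:light} gives the better bound $\ell_0(f_t)\le1/M+\theta\Lambda$. Iterating Proposition~\ref{prop:heavy} from time $T$ to time $2T$ yields
\begin{equation}
\ell(f_{2T})\le27\max\Big\{\e^{-T/(8M)}\Lambda,\ 460\Big(\frac1M+\theta\Lambda\Big)\Big\}\le\frac{CJ\log M}{M}.
\end{equation}
After decreasing $c$ if necessary, we conclude that every $f$ satisfies
\begin{equation}\label{eq:contract}
\ell(K^{2T}f)\le\eta\,\ell(f),\qquad\text{where }\eta=\Big(\frac{J\log M}{M}\Big)^{1/2}\le\frac12 .
\end{equation}

Any two graphs are at most $M/2$ switches apart. Applying~\eqref{eq:contract} repeatedly to the indicator of a set thus gives
\begin{equation}
\max_{G\in\Omega}\|K^{2Tj}(G,\cdot)-\pi\|_{\mathrm{TV}}\le M\eta^{j}.
\end{equation}
The choice $j=\lceil\log(M/\delta)/\log(1/\eta)\rceil$ proves the upper bound in~\eqref{eq:mainmix}. Applying~\eqref{eq:contract} to a nonconstant eigenfunction gives $\lambda_*^{2T}\le\eta$. Since $\log(1/\eta)\le T$, this implies $1-\lambda_*\ge\log(1/\eta)/(4T)$, which is the upper bound in~\eqref{eq:mainrel}. The lower bounds are proved in Section~\ref{sec:lower}.

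\section{Preliminaries}\label{sec:prelim}

We first show that most edges can be switched with any given edge. We then describe the chain in terms of transpositions.

\subsection{Far edges}

Let $G\in\Omega$ and $U\subseteq[n]$. An edge of $G$ is \emph{far from $U$} when neither of its endpoints is a hub, lies in $U$, or has a neighbor in $U$.

\begin{lemma}\label{lem:far}
All but at most $(2|U|+1)J$ edges of $G$ are far from $U$. Every pair that contains an endpoint of a far edge is light.
\end{lemma}
\begin{proof}
By~\eqref{eq:J}, the hubs, the vertices in $U$ and their neighbors have total degree at most $J+|U|J+|U|J$. The second claim is the last part of~\eqref{eq:J}.
\end{proof}

With the help of far edges, two nearby graphs can be joined without using any heavy pair on which they agree:

\begin{lemma}\label{lem:route}
Let $G,G'\in\Omega$ satisfy $|G\setminus G'|\le6$, and let $h$ be the number of heavy pairs in $G\triangle G'$. Then
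\begin{equation}
|f(G)-f(G')|\le h\,\ell_1(f)+23\,\ell_0(f).
\end{equation}
In particular, \eqref{eq:27} holds.
\end{lemma}
\begin{proof}
Let $k=|G\setminus G'|=|G'\setminus G|$, and let $U$ be the set of endpoints of the pairs in $G\triangle G'$. Every vertex has the same degree in $G\setminus G'$ as in $G'\setminus G$, so $|U|\le12$. Choose edges $e_1,\dots,e_k$ of $G$ one by one, with $e_i$ far from $U\cup e_1\cup\dots\cup e_{i-1}$. This is possible by Lemma~\ref{lem:far}, since $45J<M/2$. These edges are disjoint and also belong to $G'$. Let $W$ be the set of their $2k$ endpoints. Neither $G$ nor $G'$ has an edge between $W$ and $U$. Therefore, for every map $\varphi\colon W\to U$, the graph
\[
G_\varphi=\big((G\cap G')\setminus\{e_1,\dots,e_k\}\big)\cup\{z\varphi(z)\colon z\in W\}
\]
is simple.

Starting from $G$, switch the $i$th edge $uv$ of $G\setminus G'$ with $e_i=yz$, creating $uy$ and $vz$. All pairs in this switch are light, except possibly $uv$. After $k$ such switches we reach a graph $G_\varphi$. In the same way, $k$ switches lead from $G'$ to a graph $G_{\varphi'}$. Every $u\in U$ has equally many preimages under $\varphi$ and $\varphi'$. Hence $\varphi'$ arises from $\varphi$ by at most $2k-1$ exchanges of two values, and each exchange is either trivial or a light switch.

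We have joined $G$ to $G'$ by at most $4k-1\le23$ switches. Exactly $h$ of them involve one heavy pair, and the others are light. For~\eqref{eq:27}, use that a single switch has $h\le4$.
\end{proof}

\subsection{Words and transpositions}

Divide the set of \emph{positions} $[M]$ into the \emph{slots} $\{1,2\},\{3,4\},\dots$, and write $\bar i$ for the other position in the slot of $i$. A \emph{word} is a map $x\colon[M]\to[n]$ that takes each value $v$ exactly $d_v$ times. The slot $\{i,\bar i\}$ carries the edge $x_ix_{\bar i}$. A word is \emph{simple} when these edges form a simple graph. We regard functions on $\Omega$ as functions of simple words.

For a permutation $\rho$ of $[M]$, write $x\rho=x\circ\rho$, and let
\begin{equation}
\Phi(x,\rho)=\begin{cases}x\rho&\text{if $x\rho$ is simple},\\ x&\text{otherwise}.\end{cases}
\end{equation}
In the first case we say that $\rho$ is \emph{accepted}. A transposition $(i\,j)$ with $j\ne\bar i$ \emph{proposes} the pairs $x_ix_{\bar j}$ and $x_jx_{\bar i}$. A given pair $uv$ is proposed by at most $2d_ud_v$ transpositions.

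Put $r=q/2$, so that $\frac12M^{-2}\le r\le2M^{-2}$. Let the random permutation $\rho$ equal each transposition with probability $r$, and the identity with the remaining probability. An accepted transposition either leaves the graph unchanged or performs a switch. Every switch is performed by exactly two transpositions. Hence
\begin{equation}\label{eq:lump}
Kf(x)=\expec\big[f(\Phi(x,\rho))\big].
\end{equation}

Now suppose that $x$ and $y=x\sigma$ are both simple, where $\sigma=(a\,b)$. We call $\sigma$ a \emph{mark}. The one or two slots that contain $a$ or $b$ are \emph{marked}, and $Z=\{a,\bar a,b,\bar b\}$ is the set of their positions. The \emph{marked edges} are the edges that $x$ or $y$ carries in these slots, so there are at most four of them. Let $U=\{x_i\colon i\in Z\}$. We say that $\rho$ is
\begin{itemize}
\item \emph{regular} if $\rho=(i\,j)$, where $i\in Z$ and the edge of $x$ in the slot of $j$ is far from $U$;
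\item \emph{neutral} if it moves no position in $Z$ and proposes no marked edge in $x$.
\end{itemize}
The identity is neutral.

\begin{lemma}\label{lem:types}
In this setting, the following hold.
\begin{enumerate}
\item At most $72J$ transpositions move a position in $Z$ without being regular. Every position in $Z$ is moved by at least $M/2-9J$ regular transpositions.
\item A regular transposition is accepted in both $x$ and $y$. In each of the two words, both new edges are light.
\item If $\rho$ is neutral, then $\Phi(y,\rho)=\Phi(x,\rho)\sigma$, and the marked edges do not change.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|U|\le4$, at most $9J$ slots carry an edge that is not far from $U$. These include the marked slots, and (i) follows.

The graphs of $x$ and $y$ differ only on pairs inside $U$, so they have the same far edges. A regular transposition proposes two pairs, which join the two endpoints of a far edge to vertices of $U$. These pairs are distinct, absent from the graph, light, and not loops. This proves (ii).

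A neutral transposition commutes with $\sigma$ and proposes the same pairs in $x$ and $y$. It is rejected exactly when a proposed pair is a loop, when the two proposed pairs coincide, or when one of them is carried by a slot that the transposition does not affect. The marked slots cannot cause a rejection, and the other slots agree in $x$ and $y$. Thus it is accepted in both words or in neither, which proves (iii).
\end{proof}

\section{Averaging argument for light switches}\label{sec:light}

We first couple two chains so that, with high probability, they keep differing by one transposition. We then show that the conditional law of this transposition hardly depends on its initial value. Finally, we compare with an initial transposition that does not change the graph.

\subsection{Coupling along a mark}

Let $x$ and $x\sigma$ be simple words whose marked edges are all light. Let $\rho_1,\rho_2,\dots$ be independent copies of $\rho$, and toss an independent fair coin in every step. Start from $X_0=x$, $Y_0=x\sigma$ and $\sigma_0=\sigma$, and define
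\begin{equation}
(\rho_t',\sigma_t)=\begin{cases}(\rho_t,\ \rho_t\sigma_{t-1}\rho_t)&\text{if coin $t$ shows heads},\\ (\sigma_{t-1}\rho_t\sigma_{t-1},\ \sigma_{t-1})&\text{if coin $t$ shows tails},\end{cases}
\end{equation}
and
\begin{equation}
X_t=\Phi(X_{t-1},\rho_t),\qquad Y_t=\Phi(Y_{t-1},\rho_t').
\end{equation}
The law of $\rho$ is invariant under conjugation. Given the past, $\rho_t'$ therefore has the same law as $\rho$, and both $X$ and $Y$ evolve according to~\eqref{eq:lump}. For either outcome of the coin,
\begin{equation}\label{eq:commute}
\sigma_{t-1}\rho_t'=\rho_t\sigma_t .
\end{equation}
Note that $X_t$ does not depend on the coins, and that $\sigma_t$ does not depend on which moves are accepted.

For a simple word $w$ and a transposition $\sigma'$, let $F(w,\sigma')=f(w\sigma')-f(w)$ if $w\sigma'$ is simple, and $F(w,\sigma')=0$ otherwise. Then $|F|\le\ell(f)$.

\begin{lemma}\label{lem:couple}
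With $\beta=2000J/M^2$,
\begin{equation}
\big|K^tf(x\sigma)-K^tf(x)-\expec[F(X_t,\sigma_t)]\big|\le4\beta t\max_{0\le s\le t}\ell(K^sf).
\end{equation}
\end{lemma}
\begin{proof}
Call time $s$ \emph{good} when $Y_s=X_s\sigma_s$ and all marked edges of $(X_s,\sigma_s)$ are light. Time $0$ is good. Suppose that time $s-1$ is good, and classify $\rho_s$ with respect to $(X_{s-1},\sigma_{s-1})$.

If $\rho_s$ is neutral, then $\rho_s'=\rho_s$ and $\sigma_s=\sigma_{s-1}$, and time $s$ is good by Lemma~\ref{lem:types}(iii).

If $\rho_s=(i\,j)$ is regular with $i\in Z$, then $\rho'_s=(i'\,j)$ for some $i'\in Z$, so $\rho_s'$ is regular too. Both moves are accepted by Lemma~\ref{lem:types}(ii), and~\eqref{eq:commute} gives $Y_s=X_s\sigma_s$. The mark $\sigma_s$ moves only positions in $Z\cup\{j\}$. The slot of $j$ has received a new edge in both words. In each word, a previously marked slot has either received a new edge or kept its old one. All these edges are light, so time $s$ is good.

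Every other transposition either moves a position in $Z$ without being regular, or proposes one of at most four light pairs. There are at most $72J+4\cdot200J$ of these, and their total probability is at most $872Jr\le\beta$. The first time $\zeta$ that is not good thus satisfies $\prob(\zeta\le t)\le\beta t$.

The process $K^{t-s}f(Y_s)-K^{t-s}f(X_s)$, $0\le s\le t$, is a martingale. We stop it at $\min(\zeta,t)$. If $\zeta>t$, then its final value is $F(X_t,\sigma_t)$. If $\zeta\le t$, then $X_\zeta$ and $Y_\zeta$ are at most three switches apart, so the final value has modulus at most $3\ell(K^{t-\zeta}f)$. In that case it differs from $F(X_t,\sigma_t)$ by at most $4\max_{s\le t}\ell(K^sf)$. Taking expectations proves the lemma.
\end{proof}

\subsection{Conditional law of the mark}

Let $\mu_t^\sigma$ be the conditional law of $\sigma_t$ given $\rho_1,\dots,\rho_t$, when $\sigma_0=\sigma$. This is a random probability vector indexed by the $\binom M2$ transpositions.

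\begin{lemma}\label{lem:avg}
For any two transpositions $\sigma$ and $\sigma'$,
\begin{equation}
\expec\|\mu_t^\sigma-\mu_t^{\sigma'}\|_1\le\min\big\{2,M\e^{-t/(16M)}\big\}.
\end{equation}
\end{lemma}
\begin{proof}
For a function $\phi$ on the transpositions, define $(R_\rho\phi)(\omega)=\phi(\rho\omega\rho)$. Averaging over coin $t$ gives $\mu_t^\sigma=\frac12(I+R_{\rho_t})\mu_{t-1}^\sigma$. Since $R_\rho$ is an orthogonal involution, $\frac12(I+R_\rho)$ is an orthogonal projection. It preserves the sum of $\phi$, and
\begin{equation}
\big\|\tfrac12(I+R_\rho)\phi\big\|_2^2=\|\phi\|_2^2-\tfrac14\|\phi-R_\rho\phi\|_2^2 .
\end{equation}

Write $\omega\sim\omega'$ when two transpositions share exactly one position. In that case exactly one transposition conjugates $\omega$ to $\omega'$, and conjugation by a transposition changes $\omega$ in no other way. Therefore
\begin{equation}
\expec\|\phi-R_\rho\phi\|_2^2=r\sum_{\omega}\sum_{\omega'\sim\omega}\big(\phi(\omega)-\phi(\omega')\big)^2=2r\langle\phi,\mathcal L\phi\rangle,
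\end{equation}
where $\mathcal L$ is the Laplacian of the line graph of the complete graph on $M$ points. This graph has adjacency eigenvalues $2M-4$ (simple), $M-4$ and $-2$. Hence $\langle\phi,\mathcal L\phi\rangle\ge M\|\phi\|_2^2$ when $\phi$ sums to zero. In particular, for such $\phi$,
\begin{equation}\label{eq:l2}
\expec\big\|\tfrac12(I+R_\rho)\phi\big\|_2^2\le\Big(1-\frac{rM}4\Big)\|\phi\|_2^2\le\Big(1-\frac1{8M}\Big)\|\phi\|_2^2,
\end{equation}
where we have given away a factor of two for use in the bipartite case.

Applying~\eqref{eq:l2} in every step gives $\expec\|\mu_t^\sigma-\mu_t^{\sigma'}\|_2^2\le2\e^{-t/(8M)}$. The Cauchy--Schwarz inequality now gives the second bound in the minimum. The first bound holds for any two probability vectors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
Let $G$ and $G'$ differ by a light switch. Choose a word $x$ for $G$ and a mark $\sigma=(a\,b)$ such that $x\sigma$ is a word for $G'$. We also consider the mark $\sigma'=(a\,\bar a)$. Its only marked edge is light, and $x\sigma'$ is again a word for $G$. In particular,
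\[
K^tf(x\sigma')-K^tf(x)=0.
\]
Apply Lemma~\ref{lem:couple} to $\sigma$ and to $\sigma'$, with the same sequence $(\rho_s)$. The word $X_t$ is the same in both cases, and it is a function of $\rho_1,\dots,\rho_t$. Conditioning on these and subtracting the two estimates, we obtain
\begin{equation}
|K^tf(G')-K^tf(G)|\le\Big|\expec\sum_\omega\big(\mu_t^\sigma(\omega)-\mu_t^{\sigma'}(\omega)\big)F(X_t,\omega)\Big|+8\beta t\max_{0\le s\le t}\ell(K^sf).
\end{equation}
Since $|F|\le\ell(f)$, Lemma~\ref{lem:avg} completes the proof.
\end{proof}

\section{Contribution of the heavy pairs}\label{sec:heavy}

We now show that a disagreement on a heavy pair tends to disappear. The next lemma contains the degree trade-off that is responsible for this.

\begin{lemma}\label{lem:tradeoff}
Let $G'\in\Omega$, let $uv\notin G'$ be a heavy pair, and put $P=d_ud_v$. Then $d_u,d_v>100$. Among the ordered pairs $(u',v')$ with $uu',vv'\in G'$,
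\begin{enumerate}
\item at most $P/50$ have $u'=v'$ or $u'v'\in G'$;
\item at most $P/100$ have $uu'$ heavy, and at most $P/100$ have $vv'$ heavy;
\item at most $P/10^4$ have $u'v'$ heavy.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from $P>100J\ge100\Delta$. By~\eqref{eq:J}, the number of pairs in (i) is at most $\sum_{u'}(1+d_{u'})\le2J\le P/50$.

If $uu'$ is heavy, then $d_{u'}>100J/d_u$. The degrees of the neighbors of $u$ sum to at most $J$, so there are at most $d_u/100$ such neighbors. The same holds for $v$, which proves (ii).

Finally, $\sum_{u',v'}d_{u'}d_{v'}\le J^2$. Hence at most $J/100\le P/10^4$ pairs have $d_{u'}d_{v'}>100J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:heavy}]
Light switches are covered by the term $\ell_0(Kf)$. Let $G$ and $G'$ differ by a switch with exactly one heavy pair $uv$. By symmetry we may assume that $uv\in G\setminus G'$. Put $P=d_ud_v$. Choose words $x$ and $y=x\sigma$ for $G$ and $G'$, where $\sigma=(a\,b)$ and $x$ carries $uv$ in the slot of $a$.

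We apply the same $\rho$ to both words. Let $h(\rho)$ be the number of heavy pairs on which the graphs of $\Phi(x,\rho)$ and $\Phi(y,\rho)$ disagree. Each of these graphs has at most six edges that the other one lacks, so that $h(\rho)\le12$ and Lemma~\ref{lem:route} applies. If $\rho$ is neutral, then the two graphs again differ by a switch with one heavy pair. Let $\mathcal N$ be the set of transpositions that are not neutral. By~\eqref{eq:lump},
\begin{equation}\label{eq:onestep}
|Kf(G)-Kf(G')|\le\Big(1+r\sum_{\rho\in\mathcal N}\big(h(\rho)-1\big)\Big)\ell_1(f)+23\,r|\mathcal N|\,\ell_0(f).
\end{equation}
We split the sum into three parts.

\emph{Regular transpositions.} By Lemma~\ref{lem:types}(ii), these are accepted in both words and create only light edges. The resulting words can differ only in the marked slots and in the slot of the far edge. Hence $h(\rho)\le1$. If $\rho$ moves $a$ or $\bar a$, then it removes $uv$ from $G$, and $h(\rho)=0$. By Lemma~\ref{lem:types}(i), these transpositions contribute at most $-(M-18J)$ to the sum.

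\emph{Transpositions that move no position in $Z$ and propose $uv$.} Such a transposition takes edges $uu'$ and $vv'$ from unmarked slots, and proposes $uv$ and $u'v'$. There are $(d_u-1)(d_v-1)\ge0.98P$ choices of $(u',v')$, and each corresponds to exactly two transpositions. All of them are rejected in $x$, because $uv\in G$.

If $u'=v'$ or $u'v'\in G'$, then the move is also rejected in $y$, and $h(\rho)=1$. Otherwise it is accepted in $y$. Both graphs then contain $uv$, and $h(\rho)$ is at most the number of heavy pairs among $uu'$, $vv'$ and $u'v'$. By Lemma~\ref{lem:tradeoff}, the total contribution to the sum is at most
\begin{equation}
2\Big(-0.98P+\frac P{50}+\frac{2P}{100}+\frac P{10^4}\Big)\le-P.
\end{equation}

\emph{All other transpositions in $\mathcal N$.} These either move a position in $Z$ without being regular, or propose one of the three light marked edges. There are at most $72J+600J$ of them, and each contributes at most $11$.

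Adding the three parts and using~\eqref{eq:standing}, we find
\begin{equation}
\sum_{\rho\in\mathcal N}\big(h(\rho)-1\big)\le-M+7410J-P\le-\Big(\frac M2+P\Big).
\end{equation}
Moreover, $|\mathcal N|\le4M+600J+2P\le10(M/2+P)$. Put $\nu=r(M/2+P)$. Then $1/(4M)\le\nu\le1$, since $P\le\Delta^2\le10^{-10}M^2$. Inequality~\eqref{eq:onestep} becomes
\begin{equation}
|Kf(G)-Kf(G')|\le(1-\nu)\,\ell_1(f)+230\,\nu\,\ell_0(f).
\end{equation}
If $\ell_1(f)\ge460\,\ell_0(f)$, then the right-hand side is at most $(1-\nu/2)\ell_1(f)\le(1-1/(8M))\ell_1(f)$. Otherwise it is at most $460\,\ell_0(f)$.
\end{proof}

\subsection{Lower bounds in Theorem~\ref{thm:main}}\label{sec:lower}

We start with a standard switching estimate; sharper versions can be found in~\cite{go}. A graph that contains $uv$ has at least $M/2-5J\ge M/4$ edges that are far from $\{u,v\}$, and each of them gives a switch that removes $uv$. Any graph arises from such a switch in at most $d_ud_v$ ways. Hence
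\begin{equation}\label{eq:edge}
\pi(uv\in G)\le4d_ud_v/M.
\end{equation}
Fix $G_0\in\Omega$. By~\eqref{eq:J}, $\sum_{uv\in G_0}d_ud_v\le MJ/2$, so the mean of $|G\cap G_0|$ under $\pi$ is at most $2J$. Markov's inequality gives
\begin{equation}\label{eq:overlap}
\pi\big(|G\cap G_0|\ge\sqrt{MJ}/4\big)\le8\sqrt{J/M}\le1/10.
\end{equation}

Now run the chain from a word for $G_0$ for $t\le\frac1{10}M\log(M/J)$ steps. Let $S$ be the number of slots that none of $\rho_1,\dots,\rho_t$ affects. The graph at time $t$ shares at least $S$ edges with $G_0$. In one step, a given slot is affected with probability $p\le2Mr\le4/M$, and two given slots are both affected with probability at most $4r\le8/M^2$. Therefore
\begin{equation}
\expec[S]=\frac M2(1-p)^t\ge\frac{\sqrt{MJ}}2,\qquad \mathrm{Var}(S)\le\expec[S]+\Big(\big(1+9M^{-2}\big)^t-1\Big)\expec[S]^2 .
\end{equation}
Since $M\ge10^5$, Chebyshev's inequality shows that $S\ge\sqrt{MJ}/4$ with probability at least $9/10$. By~\eqref{eq:overlap}, the total variation distance at time $t$ is at least $4/5$. This proves the lower bound in~\eqref{eq:mainmix}.

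For the relaxation time, let $uv$ be a light edge of $G_0$, which exists by Lemma~\ref{lem:far}. Let $f$ be the indicator of $\{uv\in G\}$. Then $0<\pi(f)\le1/2$ by~\eqref{eq:edge}, so the variance of $f$ is at least $\pi(f)/2$. One step removes $uv$ with probability at most $4/M$, so the Dirichlet form of $f$ is at most $4\pi(f)/M$. The spectral gap is thus at most $8/M$, which completes the proof of Theorem~\ref{thm:main}.\hfill\qed

\subsection{Proof of Theorem~\ref{thm:cases}}

Part (i) follows directly from Theorem~\ref{thm:main}. In part (ii), $J/M=d/n\le n^{-\gamma}\le M^{-\gamma/2}$, so that (i) applies.

For part (iii), put $\alpha=1/(\tau-1)\in(0,1)$. The tail bound gives $n\le M=O(n)$ and $\Delta=O(n^\alpha)$. It also shows that the vertices of degree larger than $k$ have total degree $O(nk^{2-\tau})$. Taking $k=n^{\alpha(1-\alpha)}$ yields
\begin{equation}
J\le\Delta k+O(nk^{2-\tau})=O\big(n^{1-(1-\alpha)^2}\big).
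\end{equation}
For i.i.d.\ degrees, Markov's inequality gives the same bounds on $\Delta$ and $J$ with $O_\prob$ in place of $O$. The law of large numbers gives $M\le2n\expec[D]$ w.h.p. In both cases $J\le M^{1-\gamma}$ with $\gamma=(1-\alpha)^2/2$, for large $n$ or w.h.p., respectively.

It remains to note that these sequences are graphical. The Erd\H{o}s--Gallai conditions are
\[
\sum_{i\le k}d_i\le k(k-1)+\sum_{i>k}\min(d_i,k),\qquad k\in[n].
\]
For $k\le\Delta$ they hold because $J\le n-\Delta$, and for $k>\Delta$ because $k\Delta\le k(k-1)$. Now apply (i).\hfill\qed

\subsection{Proof of Theorem~\ref{thm:conc}}

We follow the usual route from contraction to concentration; see for example~\cite{ollivier}. By~\eqref{eq:apriori} and~\eqref{eq:contract},
\begin{equation}
\sum_{s\ge0}\ell(K^sf)^2\le2T(4C_1)^2\sum_{j\ge0}\eta^{2j}\le CM\log M.
\end{equation}
Let $(G_s)$ be the chain started from a fixed graph. The process $K^{t-s}f(G_s)$, $0\le s\le t$, is a martingale, and its $s$th increment has modulus at most $2\ell(K^{t-s}f)$. The Azuma--Hoeffding inequality gives the claimed bound for $f(G_t)-K^tf(G_0)$, uniformly in $t$. Letting $t\to\infty$ proves the theorem.\hfill\qed

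\subsection{Proof of Theorem~\ref{thm:bip}}

Any two bipartite graphs with the same degrees are joined by at most $M/2$ switches that respect the bipartition~\cite{walkup}. The proofs above then need three changes, after which all estimates hold with the stated constants.

First, in Lemma~\ref{lem:route} we orient each $e_i$ so that the new edges cross the bipartition. The maps $\varphi$ and $\varphi'$ then send each side to the other one, and we only exchange values that lie on the same side.

Second, we use words in which the odd positions hold the first side and the even positions hold the second side. We allow only transpositions of two positions of equal parity, each with probability $r$. Every switch is again performed by exactly two transpositions, so~\eqref{eq:lump} holds. Each far edge supplies one position of either parity, so Lemma~\ref{lem:types} holds as stated. The two transpositions that correspond to $(u',v')$ in the proof of Proposition~\ref{prop:heavy} are both allowed. As marks we use only transpositions of two odd positions. Conjugation by a mark preserves the law of $\rho$, and conjugation by $\rho$ maps marks to marks. In Lemma~\ref{lem:avg}, the complete graph now has $M/2$ points, which gives precisely~\eqref{eq:l2}.

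Third, the proof of Proposition~\ref{prop:light} needs a different comparison mark $\sigma'$, because $(a\,\bar a)$ is no longer allowed. By~\eqref{eq:J}, a vertex of degree $\Delta$ lies in at most $\Delta/100$ heavy edges of $G$. Since $\Delta\ge2$, it lies in at least two light edges. Let $\sigma'$ exchange the odd positions in the slots of these two edges. Then $x\sigma'$ is a word for $G$ and all marked edges are light. These are the only properties of $\sigma'$ that the proof uses.

The arguments of Section~\ref{sec:overview}, Section~\ref{sec:lower} and the proof of Theorem~\ref{thm:conc} apply without change.\hfill\qed

\end{document}
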